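\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\ii}{\mathrm i}
\newcommand{\dd}{\mathrm d}
\newcommand{\x}{\mathbf x}
\newcommand{\y}{\mathbf y}
\newcommand{\e}{\mathbf e}
\newcommand{\cS}{\mathcal S}
\newcommand{\fr}{\mathrm{free}}
\newcommand{\dom}{\trianglelefteq}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\norm}[1]{\lVert #1\rVert}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\im}{Im}
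\DeclareMathOperator{\re}{Re}

\title{Local laws for arbitrary polynomials\\ in Wigner and deterministic matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider a self-adjoint noncommutative polynomial in independent $N\times N$ Wigner matrices and deterministic matrices. We prove that, with high probability, the number of its eigenvalues in every interval agrees with the prediction of free probability up to an error $N^\varepsilon$. In particular, the averaged local law holds with the optimal error at all energies and on all scales. Nothing is assumed about the polynomial, the deterministic matrices, or the regularity of the limiting density.

The result follows from an anisotropic local law for linear pencils in Wigner matrices, in which the spectral scale is a positive definite matrix. The proof combines a stochastic flow with the self-consistent comparison method of Knowles and Yin. It requires no stability estimate for the Dyson equation.
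\end{abstract}

\section{Introduction}

\subsection{Local laws and stability}
Let $Q$ be an $N\times N$ Hermitian random matrix whose eigenvalue distribution is close to a deterministic measure with Stieltjes transform $m$. The \emph{optimal averaged local law} is the high-probability estimate
\begin{equation}\label{intro_ll}
\Bigl|\frac1N\Tr(Q-z)^{-1}-m(z)\Bigr|\;\le\;\frac{N^\varepsilon}{N\im z}\,.
\end{equation}
It determines the eigenvalue density on all scales above the eigenvalue spacing. For Wigner matrices it was proved in \cite{EYY}, together with the rigidity of the eigenvalues.

The usual proof of \eqref{intro_ll} has a probabilistic and a deterministic part. One shows that the resolvent almost solves a self-consistent equation, and then that this equation is stable. The second part is where assumptions on the model enter. The anisotropic local laws of Knowles and Yin \cite{KY} for sample covariance and deformed Wigner matrices require regularity of the limiting density; see also \cite{HKR}. The laws for matrices with correlated entries \cite{AEK,EKS,EHR} require a lower bound on the covariance of the entries, known as flatness.

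\subsection{Polynomials in random matrices}
The general model built from sums and products is
\begin{equation}\label{def_Q}
Q\;=\;P(W_1,\dots,W_d,D_1,\dots,D_{d'})\,,
\end{equation}
where $P$ is a self-adjoint noncommutative polynomial, the $W_\alpha$ are independent Wigner matrices, and the $D_l$ are deterministic. Its global eigenvalue distribution is given by free probability \cite{Voi,Dyk}. On small scales one studies $Q$ through a linearization \cite{HT,And1}, which is a block matrix that is affine in the $W_\alpha$. Linearizations contain zero blocks and are not flat. Moreover, the limiting measure may have atoms, hard edges, and other singularities, at which the Dyson equation is unstable.

Anderson \cite{And2} proved a local law for the anticommutator of two Wigner matrices. Erd\H os, Kr\"uger, and Nemish \cite{EKN} proved the optimal law in the bulk for polynomials in Wigner matrices, under the hypothesis that the solution of the Dyson equation and the inverse of its stability operator are bounded. They verified this hypothesis for two families of polynomials. Fronk, Kr\"uger, and Nemish \cite{FKN} treated the spectral edges of quadratic polynomials. Very recently, the universality of the bulk statistics of polynomials in Wigner matrices was addressed in \cite{Bulk}.

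There are also results that need no stability assumption \cite{HT,Par,BBvH,BvH}, but they lose powers of $\im z$ and apply only on scales far above $N^{-1}$. For polynomials in GUE matrices, Banna and Mai \cite{BM} obtained a rate of convergence $N^{-c}$ in the Kolmogorov distance, with a small exponent depending on the degree. To our knowledge, it has remained open whether \eqref{intro_ll} holds for every polynomial and at every energy, even for Gaussian matrices and without the $D_l$.

\subsection{Outline of results}
We prove that it does. More precisely, the Kolmogorov distance between the eigenvalue distribution of \eqref{def_Q} and its free counterpart is at most $N^{-1+\varepsilon}$ with high probability (Theorem \ref{thm:main}). This implies \eqref{intro_ll} simultaneously for all $z$ in the upper half-plane, as well as eigenvalue rigidity. The Wigner matrices may be real or complex, with arbitrary third moments. The bounds are uniform in the coefficients of $P$ and in the matrices $D_l$, whose norms need not be bounded.

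The main input is an anisotropic local law for the pencil $H=A+\sum_\alpha a_\alpha\otimes W_\alpha$, where the $a_\alpha$ are $k\times k$ matrices and $A$ is arbitrary (Theorem \ref{thm:ll}). Its spectral scale $\eta$ is a positive definite $k\times k$ matrix. Its only hypothesis is a matrix version of the familiar condition $N\eta\im m\gg1$.

\subsection{Overview of the proof}
The number of eigenvalues of $Q$ below a given energy is determined by the number of negative eigenvalues of a pencil $H$. This number does not change under a congruence $H\mapsto b^*Hb$ with an invertible $k\times k$ matrix $b$. We therefore use only estimates that are invariant under congruence. The proof has three steps: (A) the local law for matrices with a Gaussian component, (B) the local law for general Wigner matrices, and (C) the choice of $\eta$.

In Step (A) we use the random characteristics of von Soosten and Warzel \cite{vSW}, here with values in the $k\times k$ matrices. Along them the resolvent is a martingale, up to a small drift. The new observation is that all error rates are bounded by $-\frac{\dd}{\dd t}\log\det\eta_t$, where $\eta_t$ is the spectral scale at time $t$. Their integral is at most $k\log N$, whatever the pencil. This takes the place of the stability estimate.

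Step (B) is the self-consistent comparison method of \cite{KY}. We interpolate linearly between the laws of the entries, bound the derivative of a high moment of the error by the same moment, and obtain a priori bounds from a bootstrapping with $O(1)$ steps. In \cite{KY} the deterministic equivalent of the resolvent is bounded. Here it is not, and the coefficients $a_\alpha$ may be large as well. We handle this by attaching each $a_\alpha$ to a neighbouring block of the resolvent, which yields weights that are bounded in mean square. Third moments are treated by moment matching \cite{TV}. Alternating between a flow and a comparison in this way is the zigzag strategy of \cite{CEH,EHR}.

In Step (C) we find a scale $\eta$ that is just above the eigenvalue spacing in all $k$ directions at once. It is an approximate critical point of a logarithmic determinant, in an argument reminiscent of operator scaling \cite{GGOW}. At this scale the local law determines the number of negative eigenvalues.

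\subsection*{Conventions}
We write $M_n$ for the complex $n\times n$ matrices, and identify $a\in M_k$ with $a\otimes1\in M_k\otimes M_N$. The traces on $M_k$ and $M_k\otimes M_N$ are denoted by $\tr$ and $\Tr$; neither is normalized. For $T\in M_k\otimes M_N$ we denote by $T_{ij}\in M_k$ its blocks and set $\av T:=\frac1N\sum_iT_{ii}$, so that $\Tr T=N\tr\av T$. We write $\re T:=(T+T^*)/2$ and $\im T:=(T-T^*)/2\ii$. The Euclidean, operator, and Hilbert--Schmidt norms are $|\cdot|$, $\norm\cdot$, and $\norm\cdot_{\rm HS}$. Constants $C$ may depend on explicitly fixed quantities, and $N$ is always large enough.

\section{Model}

\subsection{Definition of the model}
\begin{definition}[Wigner matrix]\label{def:wigner}
A \emph{Wigner matrix} is a Hermitian $N\times N$ matrix $W$ whose entries $(W_{ij}:i\le j)$ are independent and centred, with $\E|W_{ij}|^2=1/N$ for $i<j$ and $\E|\sqrt NW_{ij}|^p\le C_p$ for all $i,j,p$. We require that either $W$ is real (\emph{real type}) or $\E W_{ij}^2=0$ for $i<j$ (\emph{complex type}).
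\end{definition}

Throughout, $W_1,\dots,W_d$ are independent Wigner matrices, whose types may differ. We consider the matrix \eqref{def_Q}, where $P$ is a self-adjoint polynomial in $d+d'$ self-adjoint variables and $D_1,\dots,D_{d'}\in M_N$ are Hermitian. The numbers $d,d'$ and the degree of $P$ are fixed. The coefficients of $P$ and the matrices $D_l$ may depend on $N$ in any way. We denote the eigenvalues of $Q$ by $\lambda_1\le\dots\le\lambda_N$.

\subsection{Asymptotic eigenvalue distribution}
Let $(\mathcal A,\varphi)$ be a tracial von Neumann algebra containing $M_N$, with its normalized trace, and standard semicircular elements $s_1,\dots,s_d$, such that $M_N,s_1,\dots,s_d$ are freely independent. We define $\mu$ as the spectral distribution of $P(s_1,\dots,s_d,D_1,\dots,D_{d'})$, and $m(z):=\int(x-z)^{-1}\mu(\dd x)$. The \emph{classical locations} are
\[
\gamma_j\;:=\;\inf\{E:\mu((-\infty,E])\ge j/N\}\qquad(1\le j\le N)\,,
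\]
with $\gamma_j:=-\infty$ for $j\le0$ and $\gamma_j:=\infty$ for $j>N$.

\subsection{Pencils}
Fix $k$. For Hermitian $A\in M_k\otimes M_N$ and $a_1,\dots,a_d\in M_k$ we define the \emph{pencil} and its free counterpart
\begin{equation}\label{def_H}
H\;:=\;A+\sum_\alpha a_\alpha\otimes W_\alpha\,,\qquad H^\fr\;:=\;A+\sum_\alpha a_\alpha\otimes s_\alpha\,.
\end{equation}
We extend $\Tr$ to $M_k\otimes\mathcal A$ as $N\tr\otimes\varphi$, and denote by $\mathcal E$ the trace-preserving conditional expectation onto $M_k\otimes M_N$. For positive definite $\eta\in M_k$ we set
\[
G(\eta):=(H-\ii\eta)^{-1}\,,\qquad\Pi(\eta):=\mathcal E(H^\fr-\ii\eta)^{-1}\,,\qquad\rho(\eta):=\av{\im\Pi(\eta)}\,.
\]
The real part of the spectral parameter is absorbed into $A$. We often omit the argument $\eta$. For $b\in M_k$ let $\cS[b]:=\sum_\alpha a_\alpha ba_\alpha$, and note that $\tr b\,\cS[b']=\tr\cS[b]\,b'$. We use the following standard result; see \cite[Chapters 9 and 10]{MS} and \cite{HRS}.

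\begin{lemma}[Dyson equation]\label{lem:dyson}
The matrix $\Pi$ is the unique solution with $\im\Pi>0$ of
\[
\Pi^{-1}\;=\;A-\ii\eta-\cS[\av\Pi]\,.
\]
\end{lemma}

We abbreviate $Y:=-\im\Pi^{-1}=\eta+\cS[\rho]\in M_k$ and $\norm\x_\Pi^2:=\x^*(\im\Pi)\x$.

\section{Results}

\subsection{Basic definitions}
We use the notion of stochastic domination from \cite{EKY}.

\begin{definition}
We write $\xi\prec\zeta$ if for all $\varepsilon,D>0$ we have $\mathbb P(|\xi|>N^\varepsilon\zeta)\le N^{-D}$ for $N\ge N_0$. Here $N_0$ depends only on $\varepsilon$, $D$, the constants $C_p$, and explicitly fixed quantities. An event holds \emph{with high probability} if its complement has probability at most $N^{-D}$ for all $D$ and $N\ge N_0$.
\end{definition}

In particular, $N_0$ never depends on $A$, $a_\alpha$, $\eta$, $D_l$, the coefficients of $P$, or deterministic test vectors.

\subsection{Polynomials}
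Our main result is the following.

\begin{theorem}[Eigenvalue counting function]\label{thm:main}
For the matrix $Q$ from \eqref{def_Q} we have
\begin{equation}\label{main}
\sup_I\bigl|\#\{j:\lambda_j\in I\}-N\mu(I)\bigr|\;\prec\;1\,,
\end{equation}
where the supremum ranges over all intervals $I\subset\R$.
\end{theorem}

The exponent is optimal: if $\mu$ has no atoms, the left-hand side of \eqref{main} is at least $1$.

\begin{corollary}[Averaged local law and rigidity]\label{cor:main}
Fix $\varepsilon>0$ and set $n:=\lceil N^\varepsilon\rceil$. With high probability, \eqref{intro_ll} holds for all $z$ with $\im z>0$, and $\gamma_{j-n}\le\lambda_j\le\gamma_{j+n}$ for all $j$.
\end{corollary}

\begin{example}
Non-Hermitian deterministic matrices are covered by taking real and imaginary parts. A rectangular matrix $X$ with independent entries, normalized as the off-diagonal entries in Definition \ref{def:wigner}, is an off-diagonal block of a Wigner matrix, and can be cut out by deterministic projections. Hence Theorem \ref{thm:main} applies to $TXX^*T^*$, to $(X+T)(X+T)^*$, and to the singular values of any polynomial in such matrices and their adjoints.
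\end{example}

\begin{remark}
Theorem \ref{thm:main} leaves room for $N^\varepsilon$ eigenvalues outside the support of $\mu$. We do not address the location of these extreme eigenvalues, nor the local eigenvalue statistics.
\end{remark}

\subsection{The anisotropic local law for pencils}
\begin{definition}[Admissible scale]
Let $L\ge1$. We call $\eta$ \emph{$L$-admissible} if $N\eta^{1/2}\rho(\eta)\eta^{1/2}\ge L$, or equivalently $\eta^{-1}\le N\Psi^2\rho$, where $\Psi:=L^{-1/2}$.
\end{definition}

\begin{theorem}[Anisotropic local law]\label{thm:ll}
Fix $k$ and $\tau>0$. Let $L\ge N^\tau$ and let $\eta$ be $L$-admissible. Then for all deterministic $\x,\y\in\C^k\otimes\C^N$ we have
\begin{equation}\label{ll}
\x^*(G-\Pi)\y\;\prec\;\Psi\norm\x_\Pi\norm\y_\Pi\,,\qquad\norm{\eta^{1/2}\av{G-\Pi}\eta^{1/2}}\;\prec\;\frac1N\,.
\end{equation}
\end{theorem}

If \eqref{ll} holds, we say that \emph{the local law holds for} $(H,\eta,L)$. For $H=W-E$ we may take $L=N\eta\im m$, and \eqref{ll} then gives the usual optimal errors $\sqrt{\im m/(N\eta)}$ and $1/(N\eta)$.

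For self-adjoint $T\in M_k\otimes\mathcal A$ let $\nu(T):=\Tr\mathbf 1(T<0)$. If $T\in M_k\otimes M_N$, this is the number of negative eigenvalues of $T$. The next result has no hypothesis on the pencil.

\begin{theorem}[Inertia of a pencil]\label{thm:inertia}
Fix $k$. Then $\nu(H)-\nu(H^\fr)\prec1$.
\end{theorem}

\subsection{Outline of the paper}
Section \ref{sec:tools} contains elementary estimates. Steps (A) and (B) are carried out in Sections \ref{sec:flow} and \ref{sec:comp}, which together prove Theorem \ref{thm:ll}. In Section \ref{sec:rig} we carry out Step (C) and deduce the remaining results.

\section{Basic tools}\label{sec:tools}

For $B\ge0$ we write $T\dom B$ if $T=B^{1/2}JB^{1/2}$ with $\norm J\le1$. Equivalently, $|\x^*T\y|^2\le(\x^*B\x)(\y^*B\y)$ for all $\x,\y$; equivalently, $\bigl(\begin{smallmatrix}B&T\\T^*&B\end{smallmatrix}\bigr)\ge0$. Hence the relation is preserved by sums, by increasing $B$, and by completely positive maps such as $T\mapsto b^*Tb$, $\cS$, $\av\cdot$, and $\mathcal E$. It implies $-B\le\im T\le B$. By the Cauchy--Schwarz inequality,
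\begin{equation}\label{trace_dom}
T_1\dom B_1\,,\quad T_2\dom B_2\qquad\Longrightarrow\qquad|\Tr T_1T_2|\le\Tr B_1B_2\,.
\end{equation}

\begin{lemma}[Ward identity]\label{lem:ward}
Suppose that $\zeta:=-\im R^{-1}>0$. Then $\im R=R\zeta R^*=R^*\zeta R\le\zeta^{-1}$ and $R\dom\zeta^{-1}$. If $\psi\dom\zeta$ then $R\psi R\dom\im R$.
\end{lemma}
\begin{proof}
After conjugation by $\zeta^{1/2}$ we may assume that $\zeta=1$. Then $R$ is the resolvent of a self-adjoint operator at $\ii$, and all claims are immediate.
\end{proof}

Lemma \ref{lem:ward} applies to $G$ with $\zeta=\eta$ and to $\Pi$ with $\zeta=Y$.

For invertible $b\in M_k$ we call the substitution $(A,a_\alpha,\eta)\mapsto(b^*Ab,b^*a_\alpha b,b^*\eta b)$ a \emph{congruence}. It sends $Y$ to $b^*Yb$, and each $R\in\{G,\Pi,\rho\}$ to $b^{-1}R(b^*)^{-1}$. It preserves admissibility and the local law. We may therefore normalize either $\eta=1$ or $Y=1$.

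\begin{lemma}[Change of scale]\label{lem:mono}
For $s\ge1$ and $R\in\{G,\Pi\}$ we have
\[
s^{-1}\im R(\eta)\le\im R(s\eta)\le s\im R(\eta)\,,\qquad R(\eta)-R(s\eta)\dom s\im R(\eta)\,.
\]
In particular, if $\eta$ is $L$-admissible then so is $s\eta$.
\end{lemma}
\begin{proof}
Normalize $\eta=1$. The inequalities hold for the function $(\lambda-\ii s)^{-1}$ of $\lambda\in\R$. By functional calculus they hold for the resolvents of $H$ and $H^\fr$, and they are preserved by $\mathcal E$.
\end{proof}

\begin{lemma}\label{lem:adm}
Let $\eta$ be $L$-admissible. Then $1\le N\Psi^2\le N$ and
\begin{equation}\label{adm1}
\eta\le Y\le N\Psi^2\eta\,,\qquad\cS[\eta^{-1}]\le N\Psi^2Y\,.
\end{equation}
If in addition $Y=1$, then
\begin{equation}\label{adm2}
N^{-1}\le\eta\le1\,,\qquad a_\alpha^2\le N\Psi^2\eta\,,\qquad\norm\x_\Pi=|\Pi\x|=|\Pi^*\x|\le|\x|\,.
\end{equation}
\end{lemma}
\begin{proof}
By Lemma \ref{lem:ward} we have $\eta^{-1}\le N\Psi^2\rho\le N\Psi^2Y^{-1}$. Together with $Y=\eta+\cS[\rho]$, this gives \eqref{adm1}. If $Y=1$ then $\norm{a_\alpha\eta^{-1/2}}^2=\norm{a_\alpha\eta^{-1}a_\alpha}\le N\Psi^2$. The last claim is Lemma \ref{lem:ward} for $\Pi$.
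\end{proof}

By polarization, the local law is equivalent to the estimate $X\prec\Phi$ for the following two kinds of observables, where $\x$ and $\psi\in M_k$ are deterministic:
\begin{align}
X&=\x^*(G-\Pi)\x\,,&&\norm\x_\Pi=1\,,&\Phi&=\Psi\,,\label{obs_an}\\
X&=\Tr\psi(G-\Pi)\,,&&\psi\dom\eta\,,&\Phi&=1\,.\label{obs_av}
\end{align}

Finally, we record some rough bounds. With $V:=H-A+\cS[\av\Pi]$ we have $G^{-1}=\Pi^{-1}+V$, so that
\begin{equation}\label{res}
G=\Pi-\Pi VG=\Pi-GV\Pi\,,\qquad G-\Pi=\Pi(VGV-V)\Pi\,.
\end{equation}
Let $\eta$ be $L$-admissible and $Y=1$. Then $\norm G\le N$, and $\norm V\le CN(1+\sqrt N\max_{\alpha,i,j}|(W_\alpha)_{ij}|)\prec N$. For $\norm\x_\Pi=1$ and either observable $X$ we get from \eqref{res}
\begin{equation}\label{rough}
|G\x|+|G^*\x|+|X|\;\le\;CN(1+\norm V)^2\,.
\end{equation}
Thus all random variables below have polynomially bounded moments. We use this without further comment to discard events of probability $N^{-D}$ inside expectations.

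\section{Local law for matrices with a Gaussian component}\label{sec:flow}

In this section we carry out Step (A). Let $\eta$ be $L$-admissible with $L\ge N^\tau$, and define
\[
\eta_t\;:=\;\eta+(1-t)\cS[\rho]\qquad(0\le t\le1)\,.
\]
Let $W'_\alpha$ be Wigner matrices, and let $U_\alpha$ be a GOE or GUE matrix of the same type as $W'_\alpha$, all independent. For $t_0\in\{0,1/2\}$ define the pencil
\begin{equation}\label{def_H'}
H'\;:=\;A-(1-t_0)\re\cS[\av\Pi]+\sum_\alpha\sqrt{t_0}\,a_\alpha\otimes W'_\alpha\,.
\end{equation}
By Lemma \ref{lem:dyson}, the matrix $\Pi$ associated with $(H',\eta_{t_0})$ is the same as that associated with $(H,\eta)$. Since $\eta_{t_0}\ge\eta$, the scale $\eta_{t_0}$ is $L$-admissible for $H'$.

\begin{proposition}\label{prop:flow}
If the local law holds for $(H',\eta_{t_0},L)$, then it holds for $(H,\eta,L)$ with $W_\alpha=\sqrt{t_0}\,W'_\alpha+\sqrt{1-t_0}\,U_\alpha$.
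\end{proposition}

For $t_0=0$ we have $(H'-\ii\eta_0)^{-1}=\Pi$, so the hypothesis is trivially true. This gives the Gaussian case.

\begin{corollary}\label{cor:gauss}
Theorem \ref{thm:ll} holds if each $W_\alpha$ is a GOE or GUE matrix.
\end{corollary}

The rest of this section contains the proof of Proposition \ref{prop:flow}.

\subsection{The flow}
All errors will be expressed in terms of
\[
\beta_t\;:=\;\tr\rho\,\cS[\eta_t^{-1}]\;=\;\tr\cS[\rho]\,\eta_t^{-1}\;=\;-\frac{\dd}{\dd t}\log\det\eta_t\,.
\]
Since $\eta_0=Y\le N\eta$, and since $B\le(\tr\rho B)\rho^{-1}$ for all $B\ge0$, we have
\begin{equation}\label{beta}
\int_0^1\beta_t\,\dd t\le k\log N\,,\qquad\cS[\eta_t^{-1}]\le\beta_t\,\rho^{-1}\le\beta_tN\Psi^2\eta\,.
\end{equation}

For $t\in[t_0,1]$ let $H_t:=A+\sum_\alpha a_\alpha\otimes(\sqrt{t_0}\,W'_\alpha+B_\alpha(t))$. Here the $B_\alpha$ are independent matrix Brownian motions, independent of the $W'_\alpha$, such that $B_\alpha(t)$ has the law of $\sqrt{t-t_0}\,U_\alpha$. Then $H_1$ has the law of $H$. We define $Z_t\in M_k$ through
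\[
G_t:=(H_t-Z_t)^{-1}\,,\qquad\frac{\dd}{\dd t}Z_t=-\cS[\av{G_t}]\,,\qquad Z_{t_0}=\ii\eta+(1-t_0)\cS[\av\Pi]\,.
\]
The solution exists as long as $\im Z_t$ stays bounded away from zero. We have $G_{t_0}=(H'-\ii\eta_{t_0})^{-1}$ and
\[
Z_t=\ii\eta+(1-t)\cS[\av\Pi]-\Delta_t\,,\qquad\Delta_t:=\int_{t_0}^t\cS[\av{G_s-\Pi}]\,\dd s\,.
\]

Fix $\varepsilon\in(0,\tau/4)$. Let $T$ be the first time at which $\norm{\eta_t^{1/2}\av{G_t-\Pi}\eta_t^{1/2}}\ge N^{\varepsilon-1}$, or $T:=1$ if there is none. By hypothesis, $T>t_0$ with high probability, and we work on this event. For $t\le T$ we have $\av{G_t-\Pi}\dom N^{\varepsilon-1}\eta_t^{-1}\le\rho$. Hence, by \eqref{beta},
\begin{equation}\label{Theta}
\Delta_t\dom\Theta:=N^{\varepsilon-1}\int_0^1\cS[\eta_s^{-1}]\,\dd s\,,\qquad\Theta\le\Psi\eta\,,\qquad N\tr\rho\Theta\le N^\varepsilon k\log N\,.
\end{equation}
In particular, the solution exists up to time $T$, and
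\begin{equation}\label{flow_apriori}
\tfrac12\eta_t\le\im Z_t\le2\eta_t\,,\qquad\av{\im G_t}\le2\rho\qquad(t\le T)\,.
\end{equation}

By It\^o's formula and the choice of $Z_t$,
\begin{equation}\label{ito}
\dd G_t=-G_t(\dd H_t)G_t+G_t\Gamma_tG_t\,\dd t\,,\qquad\Gamma_t:=\frac1N\sum_{\alpha\text{ of real type}}a_\alpha G_t^\top a_\alpha\,,
\end{equation}
where $\top$ denotes transposition in the factor $M_N$ only. This operation commutes with multiplication by $M_k$, and increases the norm by at most a factor $k^2$. From $G_t\dom2\eta_t^{-1}$ we therefore get
\begin{equation}\label{Gamma}
\Gamma_t\;\dom\;CN^{-1}\cS[\eta_t^{-1}]\,.
\end{equation}

Next, let $K$ be an adapted process in $M_k\otimes M_N$, and let $\Tr_1$ be the partial trace over $M_k$. We have $\Tr_1(Ka_\alpha)=\Tr_1(\eta_t^{1/2}Ka_\alpha\eta_t^{-1/2})$. The quadratic variation of $\int\Tr K\,\dd H_t$ therefore grows at a rate of at most
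\begin{equation}\label{qv}
\frac2N\sum_\alpha\norm{\Tr_1(Ka_\alpha)}_{\rm HS}^2\;\le\;\frac{2k}N\sum_\alpha\norm{\eta_t^{1/2}Ka_\alpha\eta_t^{-1/2}}_{\rm HS}^2\;=\;\frac{2k}N\Tr K^*\eta_tK\,\cS[\eta_t^{-1}]\,.
\end{equation}
Recall that a continuous martingale started at zero, whose quadratic variation is bounded by a deterministic $q^2$, has supremum $\prec q$.

\subsection{The averaged estimate}
Let $r\in[t_0,1]$ and $\psi\dom\eta_r$ be deterministic, and let $t\le r\wedge T$. Then $\psi\dom\eta_t$. For $K:=G_t\psi G_t$ we find from Lemma \ref{lem:ward} and \eqref{flow_apriori} that $K\dom2\im G_t$ and
\[
K^*\eta_tK\;\le\;4G_t^*\psi^*\eta_t^{-1}\psi G_t\;\le\;4G_t^*\eta_tG_t\;\le\;8\im G_t\,.
\]
By \eqref{trace_dom} and \eqref{ito}--\eqref{qv}, both the drift of $\Tr\psi G_t$ and the rate of its quadratic variation are bounded by $C\tr\av{\im G_t}\cS[\eta_t^{-1}]\le2C\beta_t$. Using \eqref{beta} and the hypothesis at time $t_0$, we obtain
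\begin{equation}\label{flow_av}
\sup_{t\le r\wedge T}|\Tr\psi(G_t-\Pi)|\;\prec\;1\,.
\end{equation}

We apply this for all $r\in N^{-1}\mathbb Z\cap[t_0,1]$ and the $k^2$ matrices $\psi=\eta_r^{1/2}\e_b\e_c^*\eta_r^{1/2}$. The smallest such $r\ge T$ satisfies $\eta_T\le2\eta_r$, because $\cS[\rho]\le N\eta$. Hence $\norm{\eta_T^{1/2}\av{G_T-\Pi}\eta_T^{1/2}}\prec N^{-1}$. We conclude that $T=1$ with high probability.

\subsection{The anisotropic estimate}
Let $\norm\x_\Pi=1$, and stop the process also when $|\x^*(G_t-\Pi)\x|$ reaches $1$. Until then $\x^*(\im G_t)\x\le2$. For $K:=G_t\x\x^*G_t$, the right-hand side of \eqref{qv} is
\[
\frac{2k}N\,(\x^*G_t^*\eta_tG_t\x)\,(\x^*G_t\,\cS[\eta_t^{-1}]\,G_t^*\x)\;\le\;C\beta_t\Psi^2\,,
\]
by \eqref{beta} and Lemma \ref{lem:ward}. Likewise, \eqref{Gamma} gives $|\x^*G_t\Gamma_tG_t\x|\le C\beta_t\Psi^2$. The stopped process therefore satisfies $\sup_t|\x^*(G_t-\Pi)\x|\prec\Psi$. So with high probability it is not stopped before time $1$, and $\x^*(G_1-\Pi)\x\prec\Psi$.

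\subsection{Conclusion of the proof}
It remains to pass from $G_1=(H_1-\ii\eta+\Delta_1)^{-1}$ to $G=(H_1-\ii\eta)^{-1}$. On the event $T=1$ we have
\[
G-G_1=G_1\Delta'G_1\,,\qquad\Delta':=\Delta_1+\Delta_1G\Delta_1\;\dom\;2\Theta\,,
\]
where we used $G\dom\eta^{-1}$ and $\Theta\le\eta$. By \eqref{Theta} and Lemma \ref{lem:ward} we get $G-G_1\dom4\Psi\im G_1$. This proves $X\prec\Psi$ for the observable \eqref{obs_an}. For $\psi\dom\eta$ we get from \eqref{trace_dom}, \eqref{Theta}, and \eqref{flow_apriori}
\[
|\Tr\psi(G-G_1)|=|\Tr(G_1\psi G_1)\Delta'|\le4\Tr(\im G_1)\Theta\le8N^\varepsilon k\log N\,.
\]
Since $\varepsilon$ is arbitrary, this and \eqref{flow_av} with $r=1$ prove $X\prec1$ for the observable \eqref{obs_av}. The proof of Proposition \ref{prop:flow} is complete.

\section{Self-consistent comparison}\label{sec:comp}

In this section we carry out Step (B). Let $H^0$ and $H^1$ be pencils with the same $A$ and $a_\alpha$, built from Wigner matrices $W^0_\alpha$ and $W^1_\alpha$ of the same type.

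\begin{proposition}\label{prop:comp}
Let $\eta$ be $L$-admissible with $L\ge N^\tau$. Suppose that one of the following holds.
\begin{itemize}
\item[(a)] All mixed third moments of the corresponding off-diagonal entries of $W^0_\alpha$ and $W^1_\alpha$ agree.
\item[(b)] We have $\eta\ge\cS[\rho(\eta)]$.
\end{itemize}
If the local law holds for $(H^0,s\eta,L)$ uniformly in $s\ge1$, then it holds for $(H^1,\eta,L)$.
\end{proposition}

We first show how this implies the local law in general.

\begin{proof}[Proof of Theorem \ref{thm:ll}]
Let $W'_\alpha$ be obtained from $W_\alpha$ by multiplying each upper-triangular entry by $\sqrt8\,\chi$, with independent Bernoulli variables $\chi$ of mean $1/8$. This is a Wigner matrix of the same type, whose third moments are $2^{3/2}$ times those of $W_\alpha$. Hence $\widetilde W_\alpha:=(W'_\alpha+U_\alpha)/\sqrt2$ has the same third moments as $W_\alpha$.

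Let $\eta$ be any $L$-admissible scale, and consider the pencil \eqref{def_H'} with $t_0=1/2$. Its map $\cS$ is half of the original one, so that $\eta_{1/2}$ satisfies condition (b) for this pencil. By Corollary \ref{cor:gauss} and Proposition \ref{prop:comp}, the local law holds for $(H',\eta_{1/2},L)$. By Proposition \ref{prop:flow}, it holds at $\eta$ for the pencil built from the $\widetilde W_\alpha$. Since $\eta$ was arbitrary, Proposition \ref{prop:comp} under condition (a) yields the claim.
\end{proof}

\subsection{Bootstrapping in the scale}
For $\theta\in[0,1]$ let $W^\theta_\alpha$ be the Wigner matrix each of whose entries has the law $\theta\,\mathrm{Law}(w^1)+(1-\theta)\,\mathrm{Law}(w^0)$, where $w^1$ and $w^0$ are the corresponding entries of $W^1_\alpha$ and $W^0_\alpha$. From now on, $G$ is the resolvent of the pencil built from the $W^\theta_\alpha$, and all estimates are uniform in $\theta$.

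Fix $\delta\in(0,\tau/120)$ such that $3/\delta$ is an integer, and set $\Lambda:=N^{3\delta}$. Thus
\begin{equation}\label{small}
\Lambda^{10}\Psi\;\le\;N^{-\tau/4}\,.
\end{equation}
The main step is the following result.

\begin{lemma}\label{lem:step}
Under the assumptions of Proposition \ref{prop:comp}, suppose that
\begin{equation}\label{apriori}
\x^*(G-\Pi)\y\;\prec\;\Lambda\norm\x_\Pi\norm\y_\Pi
\end{equation}
at the scale $\eta$, for all $\theta$ and all deterministic $\x,\y$. Then $X\prec\Lambda^{10}\Phi$ for all $\theta$ and for both observables \eqref{obs_an} and \eqref{obs_av}.
\end{lemma}

\begin{proof}[Proof of Proposition \ref{prop:comp}]
By Lemma \ref{lem:mono}, the assumptions, including (b), remain true if $\eta$ is replaced by $s\eta$ with $s\ge1$. For $0\le l\le3/\delta$ let $\mathbf A_l$ be the statement that $\x^*(G-\Pi)\x\prec\norm\x_\Pi^2$ at the scale $N^{3-l\delta}\eta$, for all $\theta$ and $\x$.

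To prove $\mathbf A_0$, normalize $Y(\eta)=1$, so that $N^3\eta\ge N^2$. At the scale $N^3\eta$ we then have $\norm G\le N^{-2}$, $\norm V\prec N$, and $\norm\x_\Pi\ge N\max(|\Pi\x|,|\Pi^*\x|)$. Now $\mathbf A_0$ follows from \eqref{res}.

Suppose that $\mathbf A_{l-1}$ holds. Write $\eta'=N^{3-l\delta}\eta$ and $\eta''=N^\delta\eta'$, and let $\norm\x_{\Pi(\eta')}=1$. By Lemma \ref{lem:mono} we have $\norm\x_{\Pi(\eta'')}^2\le N^\delta$. Therefore $\x^*(\im G(\eta''))\x\prec N^\delta$, and hence $\x^*(\im G(\eta'))\x\prec N^{2\delta}$. The last claim of Lemma \ref{lem:mono} then gives
\[
|\x^*(G(\eta')-G(\eta''))\x|+|\x^*(\Pi(\eta')-\Pi(\eta''))\x|\;\prec\;N^{3\delta}\,.
\]
By $\mathbf A_{l-1}$ and polarization, \eqref{apriori} holds at $\eta'$. Lemma \ref{lem:step} and \eqref{small} now yield $\mathbf A_l$.

After $3/\delta$ steps we obtain $X\prec N^{30\delta}\Phi$ at the scale $\eta$. Since $\delta$ can be taken arbitrarily small, the proposition follows.
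\end{proof}

It remains to prove Lemma \ref{lem:step}. For the rest of this section we normalize $Y=1$ and assume \eqref{apriori}.

\subsection{Chains}
Fix $\alpha$ and abbreviate $a:=a_\alpha$. Differentiating $G$ in the entry $(i,j)$ of $W_\alpha$ inserts $a\otimes\e_i\e_j^*$ or $a\otimes\e_j\e_i^*$ between two resolvents. Hence a derivative of $X$ of order $n\ge1$ in this entry is a linear combination, with bounded coefficients, of \emph{chains of length $n$}. These are
\begin{align}
\mathcal C&=G_{\x s_1}\,a\,G_{t_1s_2}\,a\cdots a\,G_{t_{n-1}s_n}\,a\,G_{t_n\x}&&\text{for \eqref{obs_an}}\,,\label{chain_an}\\
\mathcal C&=\tr\bigl(K_{t_ns_1}\,a\,G_{t_1s_2}\,a\cdots a\,G_{t_{n-1}s_n}\,a\bigr)&&\text{for \eqref{obs_av}}\,.\label{chain_av}
\end{align}
Here $(s_l,t_l)\in\{(i,j),(j,i)\}$ for each $l$, and $K:=G\psi G$. Moreover, $G_{t\x}\in\C^k$ is the $t$-th block of $G\x$, and $G_{\x s}$ is the $s$-th block of the row vector $\x^*G$. We call these two factors the \emph{ends} of the chain.

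We shall estimate chains using the weights
\[
u_i:=\bigl(\tr a\,(\im\Pi)_{ii}\,a\bigr)^{1/2}\,,\qquad v_i:=\Lambda^{-1}\bigl(|G_{\x i}\,a|+|a\,G_{i\x}|\bigr)\,,
\]
and the norms $\norm f_r:=(N^{-1}\sum_if_i^r)^{1/r}$.

\begin{lemma}\label{lem:weights}
For $R\in\{G,K\}$ and all $s,t$ we have
\begin{equation}\label{blocks}
\norm{R_{ts}\,a}\prec\Lambda u_s\,,\qquad\norm{a\,R_{ts}}\prec\Lambda u_t\,,\qquad\norm{G_{ts}}+|G_{\x s}|+|G_{t\x}|\prec\Lambda\,.
\end{equation}
Moreover, for any fixed $r\ge2$,
\begin{equation}\label{norms}
\norm u_r^r\prec(\sqrt N\Psi)^{r-2}\,,\qquad\norm v_r^r\prec(\sqrt N\Psi)^{r-2}\,\Psi^2\,.
\end{equation}
\end{lemma}
\begin{proof}
By \eqref{adm2} and \eqref{apriori}, for deterministic $\y,\y'$ we have
\[
\y^*G\y'\prec\Lambda\min\bigl(\norm\y_\Pi|\y'|,\;|\y|\norm{\y'}_\Pi\bigr)\,,\qquad\y^*(\im G)\y\prec\Lambda\norm\y_\Pi^2\,.
\]
Since $K\dom\im G$, the first bound also holds for $K$. Now \eqref{blocks} follows from $\norm{(a\e_b)\otimes\e_i}_\Pi\le u_i$.

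Next, $\norm u_2^2=\tr a\rho a\le\tr\cS[\rho]\le k$, and $u_i^2\le\tr a^2\le kN\Psi^2$. By \eqref{adm2} and Lemma \ref{lem:ward},
\[
\Lambda^2\sum_iv_i^2\;\le\;2|aG^*\x|^2+2|aG\x|^2\;\le\;4N\Psi^2\,\x^*(\im G)\x\;\prec\;\Lambda N\Psi^2\,.
\]
Hence $\norm v_2\prec\Psi$ and $\max_iv_i\prec\sqrt N\Psi$. This proves \eqref{norms}.
\end{proof}

In the next lemma, the lengths of the chains and the choice between $(i,j)$ and $(j,i)$ at each position are fixed as $i$ and $j$ vary.

\begin{lemma}\label{lem:chains}
Let $\mathcal C_1,\dots,\mathcal C_q$ be chains of total length $n$. Then
\begin{equation}\label{chain_bound}
N^{-n/2}\sum|\mathcal C_1\cdots\mathcal C_q|\;\prec\;(\Lambda^{10}\Phi)^q
\end{equation}
in each of the following cases:
\begin{itemize}
\item[(i)] the sum is over $i<j$, and $n\ge4$;
\item[(ii)] the sum is over $i=j$, and $n\ge2$;
\item[(iii)] the sum is over $i<j$, $n=3$, and condition (b) holds.
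\end{itemize}
\end{lemma}
\begin{proof}
Consider a chain \eqref{chain_an} of length $h$. We may attach every $a$ to the block on its left, or every $a$ to the block on its right. By \eqref{blocks}, these two choices give
\begin{equation}\label{left_right}
|\mathcal C|\prec\Lambda^{h+1}\,v_{s_1}u_{s_2}\cdots u_{s_h}\,,\qquad|\mathcal C|\prec\Lambda^{h+1}\,u_{t_1}\cdots u_{t_{h-1}}v_{t_h}\,.
\end{equation}
For a chain \eqref{chain_av}, the same bounds hold with $v$ replaced by $u$.

(i) Take the geometric mean of the two bounds \eqref{left_right} for each chain. Since $\{s_l,t_l\}=\{i,j\}$, we get
\[
|\mathcal C_1\cdots\mathcal C_q|\;\prec\;\Lambda^{2n}\prod_{l=1}^nf_l(i)^{1/2}\prod_{l=1}^ng_l(j)^{1/2}\,,
\]
where each $f_l$ and $g_l$ is either $u$ or $v$. In the case \eqref{obs_an}, exactly $2q$ of them are $v$; in the case \eqref{obs_av}, none is. By H\"older's inequality and \eqref{norms} with $r=n/2$, the left-hand side of \eqref{chain_bound} is
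\[
\prec\;\Lambda^{2n}N^{2-n/2}\prod_l\norm{f_l}_{n/2}^{1/2}\norm{g_l}_{n/2}^{1/2}\;\prec\;\Lambda^{2n}\Psi^{n-4}\,\Phi^{4q/n}\,.
\]
If $\Phi=1$, this is at most $\Lambda^8$ by \eqref{small}. If $\Phi=\Psi$, set $\omega:=n-4+4q/n$. Then $\omega-q=(n-4)(1-q/n)\ge0$ and $n\le\omega+4\le5\omega$. Hence $\Lambda^{2n}\Psi^\omega\le(\Lambda^{10}\Psi)^\omega\le(\Lambda^{10}\Psi)^q$.

(ii) Use the first bound of \eqref{left_right}, H\"older's inequality, and \eqref{norms} with $r=n$. This gives $\Lambda^{2n}\Psi^{n-2}\Phi^{2q/n}$. We conclude as in (i), with $\omega:=n-2+2q/n$.

(iii) Condition (b) and $Y=1$ imply $\eta\ge1/2$. Hence $\norm G\le2$, both $GG^*$ and $G^*G$ are bounded by $2\im G$, and $K^*K\le8\im G$. For $R\in\{G,K\}$ we get
\begin{equation}\label{l2}
\sum_s\bigl(|G_{\x s}|^2+|G_{s\x}|^2\bigr)\prec\Lambda\,,\qquad\sum_{s,t}\norm{R_{ts}\,a}^2\le8\Tr a(\im G)a\prec\Lambda\sum_iu_i^2\le k\Lambda N\,.
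\end{equation}
Attach each $a$ to the block on its left, except for the first $a$ of a chain \eqref{chain_an}, which we bound by $\sqrt N\Psi$. What remains is a product of factors, each depending on $i$, on $j$, or on both. Each of $i$ and $j$ occurs three times as a subscript, and hence in at least two different factors. We apply the Cauchy--Schwarz inequality first in $j$ and then in $i$, and bound surplus factors using $\ell^\infty\le\ell^2$. This shows that the sum over $i,j$ is at most the product of the $\ell^2$ norms of the factors.

By \eqref{l2}, an end has $\ell^2$ norm $\prec\Lambda^{1/2}$, and any other factor has $\ell^2$ norm $\prec(\Lambda N)^{1/2}$. In the case \eqref{obs_an} there are $2q$ ends and $3-q$ other factors, so the sum is $\prec\Lambda^3(\sqrt N\Psi)^qN^{(3-q)/2}=\Lambda^3N^{3/2}\Psi^q$. In the case \eqref{obs_av} there are three factors, and the sum is $\prec(\Lambda N)^{3/2}$.
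\end{proof}

\subsection{Interpolation and proof of Lemma \ref{lem:step}}
Fix an even $p$ and set $F:=|X|^p$. For an entry $e=(\alpha,i,j)$ with $i\le j$, let $F_e(\cdot)$ be $F$ regarded as a function of that entry. Let $w$ be the entry of $W^\theta_\alpha$. Let $w^0$ and $w^1$ be copies of the entries of $W^0_\alpha$ and $W^1_\alpha$, independent of everything else. The joint law of all entries is a product of laws that are affine in $\theta$, so
\begin{equation}\label{interp}
\frac{\dd}{\dd\theta}\E F\;=\;\sum_e\E\bigl[F_e(w^1)-F_e(w^0)\bigr]\,.
\end{equation}

We expand both terms around $w$ up to a fixed order $\ell-1$, and take the expectation in $w^0$ and $w^1$. The coefficient of a derivative of order $n=n_1+n_2$ is a constant times
\[
\E\bigl[(w^1-w)^{n_1}(\overline{w^1-w})^{n_2}-(w^0-w)^{n_1}(\overline{w^0-w})^{n_2}\,\big|\,w\bigr]\;\prec\;N^{-n/2}\,.
\]
It vanishes if the moments of $w^0$ and $w^1$ agree up to order $n$. Thus the only terms that survive have $n\ge2$ if $i=j$; they have $n\ge4$ if $i<j$ and (a) holds; and they have $n\ge3$ if $i<j$ and (b) holds. These are the cases covered by Lemma \ref{lem:chains}.

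By the Leibniz rule, a derivative of $F$ of order $n$ is bounded by a sum of $O(1)$ terms $|X|^{p-q}|\mathcal C_1\cdots\mathcal C_q|$, where $1\le q\le p$ and the chains have total length $n$. All these terms are evaluated at the same matrix, that built from the $W^\theta_\alpha$. By Lemma \ref{lem:chains}, their total contribution to \eqref{interp} is bounded, for any $\varepsilon>0$, by
\begin{equation}\label{main_terms}
CN^\varepsilon\sum_{q=1}^p(\Lambda^{10}\Phi)^q\,\E|X|^{p-q}+N^{-p}\,.
\end{equation}

We now estimate the remainder of the expansion. Moving the entry along the segment from $w$ to $w^0$ or $w^1$ adds to the pencil a matrix $\Delta$ supported on $\C^k\otimes\operatorname{span}(\e_i,\e_j)$. Since $\norm a\le\sqrt N\Psi$, we have $\norm\Delta\prec\Psi$ uniformly on the segment. Let $g$ be the compression of $G$ to this subspace, so that $\norm g\prec\Lambda$ by \eqref{blocks}. The compression of the perturbed resolvent is $g(1+\Delta g)^{-1}$, and by \eqref{small} its norm is also $\prec\Lambda$. We bound the ends, the blocks of $K$, and $X$ using \eqref{rough} and $\norm G\le N$. It follows that the derivatives of $F_e$ of order $\ell$ are $\prec N^{Cp}(\Lambda\sqrt N\Psi)^\ell$ uniformly on the segment, where $C$ does not depend on $\ell$. The remainders therefore contribute at most $N^{3+Cp}(\Lambda\Psi)^\ell+N^{-p}$ to \eqref{interp}. By \eqref{small}, this is at most $2N^{-p}$ for large enough $\ell$.

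Applying Young's inequality to \eqref{main_terms}, and using $\Phi\ge N^{-1/2}$, we arrive at the self-consistent estimate
\[
\Bigl|\frac{\dd}{\dd\theta}\E|X|^p\Bigr|\;\le\;C\,\E|X|^p+C(N^\varepsilon\Lambda^{10}\Phi)^p\,.
\]
At $\theta=0$ we have $\E|X|^p\le(N^\varepsilon\Phi)^p$ by assumption. Gr\"onwall's inequality yields $\E|X|^p\le C(N^\varepsilon\Lambda^{10}\Phi)^p$ for all $\theta$. Since $p$ and $\varepsilon$ are arbitrary, Lemma \ref{lem:step} follows from Markov's inequality. This completes the proof of Proposition \ref{prop:comp}, and hence of Theorem \ref{thm:ll}.

\section{Eigenvalue rigidity}\label{sec:rig}

In this section we carry out Step (C) and prove the remaining results. We shall use the law of inertia,
\begin{equation}\label{sylvester}
\nu(R^*TR)=\nu(T)\qquad\text{for invertible }R\in M_k\otimes\mathcal A\,.
\end{equation}
To see this, suppose that the left-hand side is larger. The projection onto the range of $R\,\mathbf 1(R^*TR<0)$ has trace $\nu(R^*TR)$, so this range contains a nonzero vector from the range of $\mathbf 1(T\ge0)$. This is impossible, since the quadratic form of $T$ is negative on it. The reverse inequality follows by symmetry.

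\subsection{Choice of the scale}
Let $\mu_H$ be the spectral distribution of $H^\fr$, normalized to have mass one.

\begin{lemma}\label{lem:scale}
Suppose that $\int\log|x|\,\mu_H(\dd x)>-\infty$. Then for every $\kappa\in(0,1)$ there is an $\eta>0$ such that $\kappa/2\le\eta^{1/2}\rho(\eta)\eta^{1/2}\le3\kappa/2$.
\end{lemma}
\begin{proof}
The spectrum of $H^\fr-\ii\eta$ lies in the open lower half-plane. Using the principal branch of the logarithm, define
\[
\Omega(\eta)\;:=\;\frac1N\re\Tr\log(H^\fr-\ii\eta)\,.
\]
Its differential is $\dd\Omega=\tr\rho(\eta)\,\dd\eta$, so $\Omega$ is increasing in $\eta$. Comparing $\eta$ with $s\cdot1$ and letting $s\downarrow0$, we find $\Omega(\eta)\ge\Omega_0:=k\int\log|x|\,\mu_H(\dd x)$.

Next, $\rho(s\eta)\le(s\eta)^{-1}$ by Lemma \ref{lem:ward}, so $s\mapsto\Omega(s\eta)-k\log s$ is nonincreasing. Its limit as $s\to\infty$ is $\log\det\eta$. Hence also $\Omega(\eta)\ge\log\det\eta$. Combining the two bounds, we get
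\[
f(\eta)\;:=\;\Omega(\eta)-\kappa\log\det\eta\;\ge\;(1-\kappa)\Omega_0\;>\;-\infty\,.
\]

Set $J(\eta):=\eta^{1/2}\rho(\eta)\eta^{1/2}-\kappa$, so that $\norm J\le1$, and consider the flow $\dot\eta=-\eta^{1/2}J(\eta)\eta^{1/2}$ with $\eta(0)=1$. Since $-\eta\le\dot\eta\le\eta$, it exists for all times. Along it we have $\dot f=-\tr J^2$. As $f$ is bounded from below, $\norm J\le\kappa/2$ at some time.
\end{proof}

\subsection{Proof of Theorem \ref{thm:inertia}}
Suppose first that the hypothesis of Lemma \ref{lem:scale} holds. Fix $\tau\in(0,1)$, and choose $\eta$ as in that lemma with $\kappa:=2N^{\tau-1}$. Then $\eta$ is $N^\tau$-admissible. By \eqref{sylvester}, we may apply a congruence and assume that $\eta=1$. We then have
\begin{equation}\label{few}
\im\Tr(H^\fr-\ii)^{-1}=N\tr\rho\le3kN^\tau\,,
\end{equation}
and $\norm{a_\alpha}\le N$ by \eqref{adm1}.

Define $g(s):=\Tr(H-\ii s)^{-1}-\Tr(H^\fr-\ii s)^{-1}$. By Theorem \ref{thm:ll} and Lemma \ref{lem:mono} we have $g(s)\prec1/s$ uniformly in $s\ge1$. Since $|g'|\le2kN$ on $[1,\infty)$, this bound holds simultaneously for all $s\in[1,N^3]$. For larger $s$ we compare both resolvents with $(A-\ii s)^{-1}$, which gives $|g(s)|\le kN(\norm{H-A}+\norm{H^\fr-A})s^{-2}$. The sum of the two norms is $\prec N^{3/2}$. Therefore
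\begin{equation}\label{g_bound}
|g(1)|+\int_1^\infty|g(s)|\,\dd s\;\prec\;1\,.
\end{equation}

For $\lambda\in\R$ we have $\int_1^\infty\re(\lambda-\ii s)^{-1}\,\dd s=\arctan\lambda$. Expanding at $\lambda=\pm\infty$, we find
\[
\Bigl|\mathbf 1(\lambda<0)-\frac12+\frac1\pi\int_1^\infty\re\frac1{\lambda-\ii s}\,\dd s+\frac1\pi\re\frac1{\lambda-\ii}\Bigr|\;\le\;C\im\frac1{\lambda-\ii}\,.
\]
We apply this to $H$ and to $H^\fr$, take traces, and subtract. By \eqref{few} and \eqref{g_bound} we get $\nu(H)-\nu(H^\fr)\prec N^\tau$. Since $\tau$ is arbitrary, the claim follows.

We now turn to the general case. By Fubini's theorem, $\int\log|x+t|\,\mu_H(\dd x)>-\infty$ for almost every $t$. For fixed $N$, choose a sequence of such $t_n\downarrow0$. Then $\nu(H+t_n)\to\nu(H)$ and $\nu(H^\fr+t_n)\to\nu(H^\fr)$. The estimate just proved is uniform in $A$, so it holds for $A+t_n$ with the same $N_0$. The theorem follows from Fatou's lemma.

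\subsection{Linearization and proof of Theorem \ref{thm:main}}
We use a version of the linearization trick \cite{HT,And1}, which we recall for completeness. Let $x=(x_1,\dots,x_{d+d'})$ be the variables of $P$. Let $\mathbf v$ be the column vector of all words in $x$ of length at most $\deg P$, and let $n$ be their number. One entry of $\mathbf v$ is the empty word $1$. Since $P=(P+P^*)/2$, there is a Hermitian $B\in M_n$ such that $P=\mathbf v^*B\mathbf v$.

Let $T$ be the $n\times n$ matrix, indexed by words, that has $1$ on the diagonal, $-x_l$ in the positions $(x_lw,w)$, and $0$ elsewhere. It is affine in $x$ and unipotent, hence invertible. Moreover, $T\mathbf v=\e$, where $\e$ is the basis vector of the empty word. For $E\in\R$ define
\[
\mathcal L(E):=\begin{pmatrix}-E&0&\e^*\\0&B&T^*\\\e&T&0\end{pmatrix}.
\]
Its lower right $2n\times2n$ block is
\[
\begin{pmatrix}B&T^*\\T&0\end{pmatrix}=R^*\begin{pmatrix}0&1\\1&0\end{pmatrix}R\,,\qquad R:=\begin{pmatrix}T&0\\\frac12(T^*)^{-1}B&1\end{pmatrix}.
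\]
The Schur complement of this block is $-E+\e^*(T^*)^{-1}BT^{-1}\e=P-E$.

Evaluating $\mathcal L(E)$ at $(W,D)$ gives a pencil $H$ with $k=2n+1$, and evaluating it at $(s,D)$ gives $H^\fr$. By \eqref{sylvester},
\[
\nu(H)=\#\{j:\lambda_j<E\}+nN\,,\qquad\nu(H^\fr)=N\mu((-\infty,E))+nN\,.
\]
Theorem \ref{thm:inertia} therefore yields $\#\{j:\lambda_j\in I\}-N\mu(I)\prec1$ for $I=(-\infty,E)$, uniformly in $E$. Applying this to $-P$, we get the same bound for $I=(-\infty,E]$.

By a union bound, both estimates hold simultaneously for $E=\gamma_1,\dots,\gamma_N$. Each interval $(\gamma_j,\gamma_{j+1})$ with $0\le j\le N$ has $\mu$-measure at most $1/N$. By monotonicity, the estimates thus hold simultaneously for all $E\in\R$. Every interval is a difference of two half-lines, and Theorem \ref{thm:main} is proved.

\begin{proof}[Proof of Corollary \ref{cor:main}]
Let $h(E):=\#\{j:\lambda_j\le E\}-N\mu((-\infty,E])$. Integrating by parts, we get
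\[
\bigl|\Tr(Q-z)^{-1}-Nm(z)\bigr|=\Bigl|\int\frac{h(E)}{(E-z)^2}\,\dd E\Bigr|\le\frac{\pi\sup|h|}{\im z}\,,
\]
and \eqref{intro_ll} follows from \eqref{main}. Next, with high probability the left-hand side of \eqref{main} is less than $n=\lceil N^\varepsilon\rceil$. On this event, if $j+n\le N$ then at least $j$ eigenvalues lie in $(-\infty,\gamma_{j+n}]$. If $j-n\ge1$ then fewer than $j$ eigenvalues lie in $(-\infty,\gamma_{j-n})$. Hence $\gamma_{j-n}\le\lambda_j\le\gamma_{j+n}$.
\end{proof}

\end{document}
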